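\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem \ref{main}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\begin{document}

\title[Convex anisotropic mean curvature flow]{Type II Singularities of Convex Solutions to Anisotropic Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We show that Huisken's theorem on convex hypersurfaces does not extend to anisotropic mean curvature flow, and we find the threshold at which it fails for hypersurfaces of revolution. To a smooth, rotationally symmetric anisotropy we associate an explicit number $\Lambda$. If $\Lambda>0$, every convex hypersurface of revolution converges, after rescaling, to a self-similar solution. If $\Lambda<0$, we construct convex solutions that become infinitely elongated as they shrink to a point, with a type II singularity modelled on two translators, and we determine the exact blow-up rate. For some explicit anisotropies, in every dimension $n\geq2$, this happens to all convex hypersurfaces of revolution.

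\section{Introduction}

Let $n\geq2$, and write points of $\rr^{n+1}$ as $(x,z)\in\rr^n\times\rr$. Fix two smooth, positive, one-homogeneous functions on $\rr^{n+1}\setminus\{0\}$, a surface energy $\gamma$ and a mobility $m$, with $D^2\gamma(\nu)$ positive definite on $\nu^\perp$. A family of closed hypersurfaces $M_t$, with position $X$ and outward unit normal $\nu$, solves Anisotropic Mean Curvature Flow (AMCF) if
\[X_t=-V\nu,\qquad V=m(\nu)H_\gamma,\qquad H_\gamma=\operatorname{div}_{M_t}D\gamma(\nu).\]
When $\gamma$ is the Euclidean norm, $H_\gamma$ is the mean curvature $H$. Our hypersurfaces will be strictly convex, meaning that all principal curvatures are positive. A \emph{shrinker} is a closed, strictly convex hypersurface with $V=\langle X,\nu\rangle$; it evolves by homothety. A singularity at time $T$ is of \emph{type I} if $\sqrt{T-t}\max V$ stays bounded, and of \emph{type II} otherwise.

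In the isotropic case, Huisken \cite{Hu} proved that convex hypersurfaces shrink to round points. For curves, AMCF takes the form $V=g(\nu)\kappa$ and models the motion of phase boundaries \cite{AG}. There, by work of Gage and Li \cite{Ga,GL} (see also \cite{An98,DGM}), convex curves subconverge after rescaling to shrinkers, whatever the factor $g$. In higher dimensions, Andrews \cite{An01} proved convergence to the Wulff shape for the volume preserving flow. For the unconstrained flow, Paolini and Pasquarelli \cite{PP} found unstable Wulff shapes in the crystalline, hence non-smooth, setting. To our knowledge it has remained open whether convex solutions to smooth AMCF must become self-similar, or even whether their singularities must be of type I.

In this paper we answer both questions in the negative. Suppose that $\gamma$ and $m$ are invariant under rotations about the $z$-axis; all hypersurfaces of revolution will have this axis. No symmetry under $z\mapsto-z$ is assumed. Evaluating at any horizontal unit vector, set
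\[\Lambda=(n-1)\,\gamma\, m_{zz}-(n-3)\,m\,\gamma_{zz},\qquad F_0=(n-1)\,m\,\gamma .\]
Our main result is the following.

\begin{mainthm}
Under AMCF, every closed, strictly convex hypersurface of revolution contracts to a point at a finite time $T$. Take this point as the origin, and let $\tau=T-t$.
\begin{enumerate}[label=(\roman*)]
\item If $\Lambda>0$, then $M_t/\sqrt{2\tau}$ converges smoothly to a shrinker.
\item If $\Lambda<0$, then for a $C^2$-open set of such hypersurfaces, containing all sufficiently elongated ellipsoids, the singularity is of type II. More precisely, let $\ell=\sqrt{|\Lambda|\tau|\log\tau|}$. Then, as $t\to T$,
\begin{enumerate}[label=(\alph*)]
\item the image of $M_t$ under $(x,z)\mapsto(x/\sqrt{2F_0\tau},\,z/\ell)$ converges to the unit sphere in the Hausdorff distance;
\item $V=\frac{\ell}{2\tau}(|\nu_z|+o(1))$ uniformly on $M_t$;
\item the parabolic rescalings by $\ell/2\tau$ about the two poles subconverge smoothly to convex translators of unit speed, moving in opposite directions.
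\end{enumerate}
\end{enumerate}
\end{mainthm}

Corollary \ref{examples} gives examples in which \emph{every} convex hypersurface of revolution develops a type II singularity, so that there is no shrinker of revolution at all. One is $V=H/(1+\lambda\nu_z^2)$ with $\lambda\geq\frac1{n-1}$, which includes surfaces in $\rr^3$. Another, for $n\geq4$, is the gradient flow $V=H_\gamma$ when the Wulff shape is a prolate ellipsoid with axis ratio at least $\sqrt{(n-1)/(n-3)}$. Both bounds are sharp. We do not exclude shrinkers without rotational symmetry. We also note that the mobility $m=\gamma$ always has $\Lambda>0$, and so falls under (i).

Our barriers have a parallel in the construction of ancient solutions to the planar flow by Bourni and Richards \cite{BR}. They join two translators that need not be mirror images of each other. The widths of the translators are integrals of the anisotropy and determine the rate at which area is lost, and a Harnack inequality recovers the translators from the solution. Our glued profiles serve as barriers rather than as initial data, and the quantity we compare is the rate at which horizontal cross-sections lose area. The positivity of the width of a planar translator prevents a solution from flattening. Two perturbed translators, joined through a neck, force it to elongate. Estimates for the ratio of the principal curvatures of a hypersurface of revolution appear, for isotropic flows, in \cite{MMW}, and the last step of (i) is Matano's zero number argument \cite{Ma}. The scales in (ii) are those that Angenent, Daskalopoulos and \v{S}e\v{s}um \cite{ADS} found, as $t\to-\infty$, for the ancient ovals of mean curvature flow, where $\Lambda=2$.

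\section{Preliminaries}

Here we set up coordinates and derive the equation on which the paper rests. Throughout, $\{M_t\}_{t\in[0,T)}$ is a maximal smooth, strictly convex solution of revolution, and $k=n-1$. The letters $c$ and $C$ denote positive constants that may change from line to line.

For a horizontal unit vector $\xi$ and $p\in\rr$, write $\gamma(p)=\gamma(\xi,p)$ and $m(p)=m(\xi,p)$, and set
\[A=m\gamma'',\qquad B=m(\gamma-p\gamma'),\qquad A_0=A(0).\]
Both $A$ and $B$ are positive, by our assumption on $D^2\gamma$, and
\[F_0=kB(0),\qquad \Lambda=2A_0+kB''(0).\]
Near $p=\pm\infty$, the functions $\gamma/|p|$ and $m/|p|$ are smooth functions of $p^{-2}$. Differentiating, we find that
\begin{equation}\label{ends}
\text{$B$ and $p^2A$ are smooth in $p^{-2}$ near $\pm\infty$, with a common limit $B_\pm>0$.}
\end{equation}

Let $(u\xi,z)$ be the point of $M_t$ whose normal is a positive multiple of $(\xi,p)$. Then $u$ and $z$ are functions of $(p,t)$. The equator is $p=0$ and the poles are $p=\pm\infty$. We write $R=u(0,t)$ for the radius of the equator and $L$ for the distance between the poles. The support function $h=u+pz$ satisfies $h_p=z$. Our main unknown is the scale-invariant quantity $y=u/z_p>0$, in terms of which
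\begin{equation}\label{shape}
u=R\exp\Big(-\int_0^p\frac{q\,dq}{y(q,t)}\Big),\qquad z_p=\frac uy,\qquad u_p=-pz_p .
\end{equation}
For example, the ellipsoid $u^2+bz^2=1$ has $y=b+p^2$. The rotational and meridian curvatures are
\begin{equation}\label{curv}
\kappa_{\rm rot}=\frac1{u\sqrt{1+p^2}},\qquad \kappa_{\rm mer}=\frac{y}{1+p^2}\,\kappa_{\rm rot}.
\end{equation}

Given a positive function $Y(p)$, we define
\[F[Y]=AY+kB,\qquad J[Y]=F-pF'-\frac{p^2F}{Y},\]
\[\N[Y]=Y^2F''+3pYF'+pF\,(2p-Y'),\]
where $F=F[Y]$. Differentiating $J=J[Y]$ gives
\begin{equation}\label{NJ}
\N[Y]=-\frac{Y^2}{p}\Big(J'+\frac{2pJ}{Y}\Big).
\end{equation}
When no argument is indicated, $F$ means $F[y]$.

\begin{proposition}\label{evol}
We have $F=V/\kappa_{\rm rot}$. At fixed $z$, $(u^2)_t=-2F$; in particular $(R^2)_t=-2F(0,t)$. At fixed $p$, we have $(u^2)_t=-2J[y]$ and
\[u^2y_t=\N[y].\]
\end{proposition}

\begin{proof}
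Since $D\gamma(\nu)=((\gamma-p\gamma')\xi,\gamma')$, we have $H_\gamma=\gamma''/z_p+k(\gamma-p\gamma')/u$. Hence $h_t=-\sqrt{1+p^2}\,V=-F/u$, and this is also the derivative of $u$ at fixed $z$. At fixed $p$, the relation $u=h-ph_p$ and \eqref{shape} give $(\log u)_t=-J[y]/u^2$. Differentiate this in $p$, differentiate $(\log u)_p=-p/y$ in $t$, and apply \eqref{NJ}.
\end{proof}

Thus, for surfaces in $\rr^3$, $2\pi F$ is the rate at which a horizontal cross-section loses area. Since the poles are umbilic, \eqref{ends} and \eqref{curv} show that $y\to\infty$ and $F\to nB_\pm$ as $p\to\pm\infty$, locally uniformly in $t$.

The coefficient of $Y''$ in $\N[Y]$ is positive. So $y$ cannot touch a function $Y(p,t)$ from below for the first time at an interior point where $u^2Y_t>\N[Y]$, nor from above where $u^2Y_t<\N[Y]$. We call this the \emph{touching principle}. Here $u\leq R$ always refers to the solution. Our barriers will depend on time through
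\[s=\int_0^tR^{-2}\,dt' .\]

\begin{lemma}\label{height}
We have $L\leq 2R+2R/\min y$. If $y\leq\eta$ for $|p|\leq\delta$, then $L\geq\frac R2\min\{1/\delta,\delta/\eta\}$.
\end{lemma}

\begin{proof}
Integrate $z_p=u/y$ over $|p|\leq1$, and use $|z_p|\leq|u_p|$ for $|p|\geq1$. This gives the first claim. For the second, if $u(\delta,t)\geq R/2$, then $z(\delta,t)-z(0,t)\geq R\delta/2\eta$. Otherwise $z(\delta,t)-z(0,t)\geq(R-u(\delta,t))/\delta\geq R/2\delta$.
\end{proof}

We also need the support function $\sigma$ on $S^n$. Let $\mathfrak r=\nabla^2\sigma+\sigma I$ and $a=mD^2\gamma$, so that $-\sigma_t=V=\tr(a\mathfrak r^{-1})$. With
\[\mathcal Lf=\tr\big(\mathfrak r^{-1}a\mathfrak r^{-1}(\nabla^2f+fI)\big),\]
we have $V_t=\mathcal LV$, $\mathcal L\sigma=V$ and $\mathcal L1\geq cV^2$. In particular $\min V$ is nondecreasing. The following estimates are due to Andrews \cite{An94} and, for Gauss curvature flow, to Tso \cite{Tso}.

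\begin{proposition}\label{harnack}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item For each $\nu\in S^n$, the function $\sqrt t\,V(\nu,t)$ is nondecreasing.
\item If all the $M_t$ enclose a fixed ball, then $V$ is bounded.
\end{enumerate}
\end{proposition}

\begin{proof}
Differentiating $V_t=\mathcal LV$ and using the Cauchy--Schwarz inequality gives $V_{tt}\geq\mathcal LV_t+2V_t^2/V$. So $Q=V_t/V$ satisfies $Q_t\geq2Q^2$ at a spatial minimum, and therefore $Q\geq-1/2t$. For (ii), choose the origin and $r_0>0$ so that $\sigma\geq2r_0$. At a spatial maximum of $w=V/(\sigma-r_0)$ we have $w_t\leq w^2(2-r_0\mathcal L1/V)\leq w^2(2-cr_0V)$, which bounds $w$.
\end{proof}

Finally, a bound for $V$ bounds all principal curvatures of a convex solution. As the flow is locally a quasilinear parabolic equation for a graph, Schauder estimates then bound all derivatives of curvature at later times. We use this without further comment.

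\section{Translators}

We now build the pieces from which our barriers are assembled.

If the rotational term $kB$ is dropped, the equation for $h$ becomes $h_t=-A/h_{pp}$, which is the planar flow of \cite{BR}. Its translator of horizontal speed $v$ has $h_{pp}=A/v$. It therefore fills a strip of width $w_0/v$, where
\[w_0=\int_\rr A\,dp\in(0,\infty).\]
A profile on which $F$ is a large constant looks like this translator near its equator. The next lemma corrects it to a supersolution, which is possible because $w_0>0$.

\begin{lemma}\label{flat}
There is a smooth bounded function $\chi$ such that, for all sufficiently large constants $\Gamma$, the function $Y$ defined by $F[Y]=\Gamma+\chi$ is positive and satisfies $\N[Y]<0$ on $\rr$.
\end{lemma}

\begin{proof}
By \eqref{ends}, $pA'<0$ for $|p|\geq P$, if $P$ is large, and $\int(-pA')\,dp=w_0>0$. Choose a compactly supported cutoff $0\leq\zeta\leq1$, equal to $1$ on $[-P,P]$, with $\int\zeta\,(-pA')>0$. Then there is $\mu>0$ such that $\zeta\,(-pA'-\mu)$ has integral zero. Let $\chi''$ be this function, with $\chi'$ compactly supported. Then
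\[\chi''+pA'=(1-\zeta)pA'-\mu\zeta<0\quad\text{on }\rr.\]
On any fixed compact interval, $Y=\Gamma/A+O(1)$ in $C^1$, so
\[\N[Y]=\Gamma^2A^{-2}(\chi''+pA')+O(\Gamma)<0\]
for large $\Gamma$. Outside a large interval $\chi$ is constant, and by \eqref{ends} we have $(1/A)'/p\geq c$ and $(B/A)'/p\leq C$. There $Y'/p>2$ for large $\Gamma$, and so $\N[Y]=-pF[Y](Y'-2p)<0$.
\end{proof}

Next we construct the two caps. By Proposition \ref{evol}, the equation $J=0$ says that each parallel keeps its radius, and so it describes the translators that move along the axis. We perturb its right-hand side in order to obtain a strict supersolution.

\begin{lemma}\label{caps}
There is $p_*>0$ with the following property. Given $C_0$, for all sufficiently small $\delta>0$ there is a smooth function $Z$ on $0<|p|\leq p_*$ with
\[\N[Z]<0,\qquad Z>\tfrac32p^2,\qquad Z(\pm\delta)=3\delta^2,\qquad F[Z](\pm p_*)>C_0 .\]
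\end{lemma}

\begin{proof}
The two sides are constructed separately and in the same way, so we take $p>0$. Let $Z$ solve $J[Z]=F_0/2$ with $Z(\delta)=3\delta^2$. Writing $F=F[Z]$, this is the first order equation
\begin{equation}\label{capode}
pF'=F\Big(1-\frac{p^2}{Z}\Big)-\frac{F_0}2 .
\end{equation}
By \eqref{NJ}, $\N[Z]=-F_0Z<0$.

At a point where $Z=\lambda p^2$ with $\lambda\in\{\frac32,3\}$, equation \eqref{capode} gives
\[pA\,(Z-\lambda p^2)'=F_0\Big(\frac12-\frac1\lambda\Big)+O(p).\]
Fix $p_*$ so small that, on $(0,p_*]$, this has the sign of $\frac12-\frac1\lambda$ and $kB\geq\frac78F_0$. As $p$ increases, $Z$ can then cross $3p^2$ only upwards and $\frac32p^2$ only downwards. Hence $\frac32p^2<Z<3p^2$ for $p<\delta$, and $Z>3p^2$ for $\delta<p\leq p_*$. In the latter range $F_0/2\leq\frac47F$, so \eqref{capode} gives $F/11\leq pF'\leq F$. Thus $Z$ exists on $(0,p_*]$, and $F(p_*)\geq\frac78F_0(p_*/\delta)^{1/11}>C_0$ for small $\delta$.
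\end{proof}

The last piece is a neck to join the caps, and it is here that $\Lambda$ enters. Let $\omega=(B/B(0))^3$, and define
\[Y^\pm=b\,\omega+p^2\pm\Big(\eps p^2+\Theta\frac{p^4}{\delta^2}\Big),\qquad |p|\leq\delta .\]
We will always take $\delta$ so small that $\frac12\leq\omega\leq2$ on this interval.

\begin{lemma}\label{neck}
Let $\eps\in(0,\frac12]$ and $\Theta\geq1$. For all sufficiently small $\delta$, and all $0<b\leq\Theta\delta^2$ and $|p|\leq\delta$,
\[\N[Y^+]\leq(\Lambda+3A_0\eps)b^2-\eps F_0p^2,\qquad \N[Y^-]\geq(\Lambda-3A_0\eps)b^2+\eps F_0p^2 .\]
\end{lemma}

\begin{proof}
Write $Y=Y^\pm$ and $F=F[Y]$. With constants depending only on $\Theta$ and the anisotropy,
\begin{gather*}
Y=b\omega+O(p^2),\qquad F=kB+O(b+p^2),\qquad F'=kB'+O(b+|p|),\\
F''=\Lambda\pm2A_0\eps+O(\delta+p^2/\delta^2).
\end{gather*}
Since $b^2p^2/\delta^2=O(\delta^2p^2)$, the three terms of $\N[Y]$ are, up to errors $O(\delta(b^2+p^2))$,
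\[(\Lambda\pm2A_0\eps)b^2,\qquad 3kbp\,\omega B',\qquad -kbp\,B\omega'\mp p^2F\Big(2\eps+4\Theta\frac{p^2}{\delta^2}\Big).\]
The terms linear in $b$ cancel, because $B\omega'=3\omega B'$. For small $\delta$ we have $F\geq\frac34F_0$, and the errors are at most $\eps(A_0b^2+\frac12F_0p^2)$.
\end{proof}

\section{Compact Solutions}

In this section we show that every solution contracts to a point, and we then glue the pieces of Section 3 to produce solutions that degenerate.

\begin{proposition}\label{bounds}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item We have $F<C_0$ for all time, where $C_0$ depends only on the anisotropy and an upper bound for $F(\cdot,0)$.
\item Let $\eps\in(0,\frac12]$, $\Theta=2$ and $a_-=\max\{0,4A_0\eps-\Lambda\}$. Let $\delta$ be sufficiently small, and let $b(s)$ solve $db/ds=-a_-b^2$ with $b(0)=\delta^2/2$. Then, for all time, $y>Y^-$ on $|p|\leq\delta$ and $y>b/4$ on $\rr$.
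\end{enumerate}
\end{proposition}

\begin{proof}
For (i), take $\Gamma$ in Lemma \ref{flat} so large that $\Gamma+\inf\chi$ exceeds $\sup F(\cdot,0)$, and hence also $nB_\pm$. A first contact between $F$ and $\Gamma+\chi$ cannot occur at a pole, and the touching principle excludes it elsewhere.

For (ii), note that $Y^-\leq2\delta^2<y(\cdot,0)$ for small $\delta$, that $Y^-(\pm\delta)<0$, and that $Y^-\geq b/2$ for $|p|\leq\delta/2$. At a first point of contact between $y$ and $Y^-$,
\[u^2Y^-_t=-\frac{u^2}{R^2}\,\omega\,a_-b^2,\qquad \N[Y^-]\geq(A_0\eps-a_-)b^2+\eps F_0p^2 .\]
If $\eps F_0p^2\geq a_-b^2$, then $\N[Y^-]>0\geq u^2Y^-_t$. Otherwise $|p|\leq Cb\leq\delta/2$, with $C$ independent of $\delta$. Then $y\geq b/2$ between $0$ and $p$, so \eqref{shape} gives $\log(R/u)\leq p^2/b\leq Cb$. Thus $\omega u^2/R^2\geq1-C\delta$, and again $u^2Y^-_t<\N[Y^-]$ if $\delta$ is small. Both cases contradict the touching principle.

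In particular, $y>b/2$ for $|p|\leq\delta/2$. For a constant $\eta\in(0,1]$ we have
\[\N[\eta]\geq cp^2-C|p|\eta-C\eta^2 ,\]
which is positive when $\eta\leq\delta^2$, $|p|\geq\delta/2$ and $\delta$ is small. As $b$ is nonincreasing, the touching principle gives $y>b/4$ for $|p|\geq\delta/2$ as well.
\end{proof}

\begin{proposition}\label{point}
The time $T$ is finite, and $M_t$ contracts to a point as $t\to T$. Moreover $s\to\infty$, $R^2$ is comparable to $T-t$, and $M_t$ encloses a ball of radius $cR$.
\end{proposition}

\begin{proof}
Since $F_0\leq F(0,t)\leq C_0$, Proposition \ref{evol} shows that $T<\infty$. We also have $y\leq C$ for $|p|\leq1$, so $L\geq cR$ by Lemma \ref{height}. The convex hull of the equator and the poles therefore contains a ball of radius $cR$.

Suppose that $R$ does not tend to zero. Then $s$ is bounded, so $y\geq c$ by Proposition \ref{bounds}. The enclosed bodies are nested, so they contain a fixed ball. By Proposition \ref{harnack}, $M_t$ converges smoothly to a convex hypersurface $M_T$. We have $\kappa_{\rm rot}=V/F\geq c$, and \eqref{curv} gives
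\[\kappa_{\rm mer}\geq\frac{c}{1+p^2},\qquad u\leq\frac{C}{\sqrt{1+p^2}} .\]
So $M_T$ is strictly convex wherever its normal is not vertical. The normal is vertical only at the poles, where $\kappa_{\rm mer}=\kappa_{\rm rot}\geq c$. Hence the flow can be continued, which is a contradiction.

Thus $R\to0$, and $R^2$ is comparable to $T-t$. As $\frac d{ds}\log R=-F(0,t)$, we have $s\to\infty$ and $R\leq Ce^{-F_0s}$. Finally $y\geq c/(1+s)$, so $L\leq C(1+s)R\to0$ by Lemma \ref{height}.
\end{proof}

We say that a solution is \emph{degenerate} if there is a constant $D>0$ such that
\begin{equation}\label{deg}
\limsup_{t\to T}\ \max_{|p|\leq\delta}y\leq D\delta^2\quad\text{for all sufficiently small }\delta>0.
\end{equation}
By Lemma \ref{height}, a degenerate solution has $L/R\to\infty$. Its singularity is of type II, because a type I bound would give $L\leq2\int_t^T\max V\leq CR$.

Suppose that $\Lambda<0$, that $a_+=|\Lambda|-4A_0\eps$ is positive, and that $db/ds=-a_+b^2$ with $b\leq\Theta\delta^2$. For small $\delta$, Lemma \ref{neck} then gives
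\begin{equation}\label{super}
\N[Y^+]\leq-(a_++A_0\eps)b^2<-\omega a_+b^2\leq u^2Y^+_t .
\end{equation}

\begin{proposition}\label{glue}
If $\Lambda<0$, the initial data of degenerate solutions include a $C^2$-open set of hypersurfaces of revolution that contains all sufficiently elongated ellipsoids.
\end{proposition}

\begin{proof}
Let $C_1=\sup F[1+p^2]$, which is finite by \eqref{ends}. Let $C_0$ be the constant of Proposition \ref{bounds}(i) for data with $F\leq C_1+1$. Fix $\Theta=3$ and $\eps\leq\frac18$ with $a_+>0$. Choose $\delta<p_*$ so small that Lemma \ref{caps} and \eqref{super} apply, and let $db/ds=-a_+b^2$ with $b(0)=\delta^2/200$.

At $|p|=\delta/4$ we have $Y^+\leq2b+\frac{21}{16}p^2<\frac32p^2<Z$. At $|p|=\delta$ we have $Y^+>4\delta^2>Z$. So we may join the caps to the neck by setting
\[\overline Y=\begin{cases}Y^+,&|p|\leq\delta/4,\\ \min\{Y^+,Z\},&\delta/4\leq|p|\leq\delta,\\ Z,&\delta\leq|p|\leq p_*.\end{cases}\]
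Consider initial data with $\sup F<C_1+1$ and with $y<\overline Y$ on $[-p_*,p_*]$. These conditions are open in $C^2$, and they hold for the ellipsoids $y=b_0+p^2$ with $b_0<\delta^2/400$.

A first contact between $y$ and $\overline Y$ cannot occur at $\pm p_*$, since $F<C_0<F[Z]$ there. At any other point it would be an interior contact with $Y^+$ or with $Z$, which \eqref{super} and Lemma \ref{caps} rule out. Hence $y<Y^+\leq2b+5p^2$ on $|p|\leq\delta$ for all time. Since $b\to0$, this gives \eqref{deg}.
\end{proof}

Under a global condition on the anisotropy, no restriction on the initial data is needed. Let $y_*=(F_0-kB)/A$, so that $F[y_*]=F_0$.

\begin{proposition}\label{all}
Suppose that, for some $\mu>0$ and all $p\in\rr$,
\begin{equation}\label{G}
p\,y_*'\geq2p^2\qquad\text{and}\qquad p\,(1/A)'\geq\mu p^2 .
\end{equation}
Then every solution is degenerate.
\end{proposition}

\begin{proof}
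The hypotheses give $A'(0)=0$, $y_*(0)=y_*'(0)=0$ and $y_*\geq p^2$. Letting $p\to\pm\infty$ in the last inequality shows that $F_0\geq nB_\pm$.

Fix $\eps>0$ and $\Gamma_0>\max\{\sup F(\cdot,0),F_0+\eps\}$. Let $\psi=(1+p^2)^{-1}$. For $\Gamma\in[F_0+\eps,\Gamma_0]$ and $0<\eta\leq\min\{\eps,1\}$, set
\[Y=y_*+\frac{\Gamma-F_0+\eta\psi}{A},\qquad\text{so that}\qquad F[Y]=\Gamma+\eta\psi .\]
Then $Y$ is comparable to $1+p^2$, uniformly in $\Gamma$ and $\eta$. Since $\psi''\leq-c$ for $|p|\leq\frac12$ and $\psi''=O(p^{-4})$ at infinity, we have $Y^2\psi''\leq-c+Cp^2$. Also $p\psi'\leq0$ and $|p(\psi/A)'|\leq Cp^2$. Together with \eqref{G}, this gives
\[\N[Y]\leq\eta(-c+Cp^2)-\mu\eps F_0p^2 .\]
Fix $\eta$ so small that the right-hand side is at most $-c'/A$ for some $c'>0$.

Now let $\Gamma(s)$ decrease from $\Gamma_0$ and tend to $F_0+\eps$ as $s\to\infty$, with $|d\Gamma/ds|<c'$. Then $u^2Y_t>\N[Y]$, and contact at the poles is impossible because $\Gamma>nB_\pm$. So $F<\Gamma(s)+\eta$ for all time. As $\eps$ was arbitrary, $\limsup_{t\to T}\sup_pF\leq F_0$. That is, $y\leq y_*+o(1)/A$, and \eqref{deg} follows.
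\end{proof}

\section{Asymptotics}

It remains to describe solutions as $t\to T$. We place the origin at the extinction point and write $\tau=T-t$, so that $\sigma(\nu,t)=\int_t^TV(\nu,t')\,dt'>0$.

\begin{proposition}\label{sharp}
If $\Lambda<0$, every degenerate solution satisfies (a), (b) and (c) of Theorem \ref{main}.
\end{proposition}

\begin{proof}
Let $D$ be as in \eqref{deg}, let $\Theta=2D+2$, and take $\eps$ and then $\delta$ small. From some time $t_0$ on, $y<(D+1)\delta^2$ for $|p|\leq\delta$. Let $db/ds=-a_+b^2$, with $b=\Theta\delta^2$ at time $t_0$. Then $y<Y^+$ at time $t_0$, and at $p=\pm\delta$ for all later times. By \eqref{super}, $y<Y^+$ persists.

Proposition \ref{bounds}(ii) gives a lower barrier $Y^-$, with its own $b$ and $\delta$. The two functions $b$ are asymptotic to $1/(a_\pm s)$, and $a_\pm=|\Lambda|\mp4A_0\eps$. Setting $\beta=1/(|\Lambda|s)$ and letting $\eps\to0$, we conclude that
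\[\beta^{-1}y(\sqrt\beta P,t)\to1+P^2\quad\text{locally uniformly in }P\in\rr .\]
In particular $F(0,t)\to F_0$. Hence
\[R^2\sim2F_0\tau,\qquad s\sim\frac{|\log\tau|}{2F_0},\qquad \frac R{\sqrt\beta}\sim\ell .\]
By \eqref{shape}, at $p=\sqrt\beta P$ we have
\begin{equation}\label{ellipse}
\frac uR\to\frac1{\sqrt{1+P^2}},\qquad \frac{z-z(0,t)}{\ell}\to\frac P{\sqrt{1+P^2}} .
\end{equation}
The part of $M_t$ between this parallel and the nearer pole has height at most $u/|p|\leq(1+o(1))\,\ell/P^2$. So (a) holds once we know that $z(0,t)=o(\ell)$.

Let $\hat u(t)$ and $\hat p(t)$ be the values of $u$ and $p$ on the cross-section $z=0$. By Proposition \ref{evol},
\[\hat u^2=2\int_t^TF(\hat p,t')\,dt'\geq2k\int_t^TB(\hat p)\,dt' .\]
This gives $\hat u\geq cR$, so $\hat p=O(\sqrt\beta)$ by \eqref{ellipse} and the monotonicity of $u$ in $|p|$. Then $B(\hat p)\to B(0)$, and the same inequality gives $\hat u/R\to1$. Thus $\hat p=o(\sqrt\beta)$, and \eqref{ellipse} yields $z(0,t)=o(\ell)$. This proves (a).

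Since $R=o(\ell)$, it follows that $\sigma=\ell\,(|\nu_z|+o(1))$ uniformly in $\nu$. Fix $\eta\in(0,1)$. By Proposition \ref{harnack}(i),
\[V(\nu,t)\leq(1+o(1))\frac{\sigma(\nu,t)-\sigma(\nu,t+\eta\tau)}{\eta\tau}=\frac\ell\tau\Big(\frac{1-\sqrt{1-\eta}}{\eta}|\nu_z|+o(1)\Big).\]
Using the interval $[t-\eta\tau,t]$ instead gives the reverse inequality, with $(\sqrt{1+\eta}-1)/\eta$ as the coefficient of $|\nu_z|$. Letting $\eta\to0$ proves (b).

For (c), take $t_j\to T$ and rescale parabolically about a pole of $M_{t_j}$ by $\lambda_j=\ell/2\tau$, evaluated at $t_j$. Since $\lambda_j^2(T-t_j)\to\infty$, part (b) shows that the rescaled speed is $|\nu_z|+o(1)$ on bounded time intervals. The curvature is therefore bounded, and a subsequence converges smoothly to a complete convex solution with $V=|\nu_z|$. The equator escapes to infinity, so the limit has $V=\nu_z$ at the upper pole and $V=-\nu_z$ at the lower pole. These are the equations for translation at unit speed, downwards and upwards respectively.
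\end{proof}

For $\Lambda>0$ we use the following theorem of Chen and Pol\'a\v cik \cite{CP} (see also \cite[Theorem 52.28]{QS}). Let $v(r,\theta)$ be a radial classical solution of $v_\theta=\Delta v+qv$ on a ball, with $q$ bounded and radial, and with $v\neq0$ on the boundary. Then the number of sign changes of $v(\cdot,\theta)$ is finite and nonincreasing in $\theta$. It drops strictly across any time at which $v=v_r=0$ somewhere, the centre included.

\begin{lemma}\label{sturm}
Let $W$ be a smooth, rotationally symmetric solution on $S^n\times I$ of a linear parabolic equation with smooth, rotationally symmetric coefficients. Suppose that $W(\cdot,\theta)\not\equiv0$ for each $\theta$ in the open interval $I$. Then, for each $\theta_0\in I$, there are only finitely many times $\theta>\theta_0$ at which $W$ vanishes at the north pole.
\end{lemma}

\begin{proof}
In terms of the polar angle $\varphi$, the equation reads
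\[W_\theta=\alpha_1W_{\varphi\varphi}+k\alpha_2\cot\varphi\,W_\varphi+\alpha_3W,\]
where the $\alpha_i$ are smooth and even about each pole, and $\alpha_1=\alpha_2$ at the poles. Given a time, choose a parallel on which $W\neq0$. For nearby times it divides $S^n$ into two caps, with $W\neq0$ near their common boundary.

On the northern cap use the coordinate $r=\int_0^\varphi\alpha_1^{-1/2}$. The equation becomes $W_\theta=W_{rr}+(k/r+d)W_r+\alpha_3W$, with $d$ smooth and odd in $r$. Then $v=W\exp(\frac12\int_0^rd)$ solves $v_\theta=\Delta v+qv$ on a ball in $\rr^n$, with $q$ bounded. The southern cap is treated in the same way. So the total number of sign changes of $W$ is finite and nonincreasing, and it drops whenever $W$ vanishes at a pole.
\end{proof}

\begin{proposition}\label{conv}
If $\Lambda>0$, then $M_t/\sqrt{2\tau}$ converges smoothly to a shrinker.
\end{proposition}

\begin{proof}
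Taking $\eps$ small in Proposition \ref{bounds}(ii) makes $a_-=0$, so $y\geq c$ for all time. Thus $L\leq CR\leq C\sqrt\tau$, and Proposition \ref{harnack}(i) gives $V\leq C\sigma/\tau\leq C/\sqrt\tau$ for $t\geq T/2$. The rescaled hypersurfaces therefore have bounded diameter and curvature, and they enclose balls of a fixed radius.

Let $\theta=-\frac12\log\tau$. Along any sequence $\theta_j\to\infty$, the rescaled flows, shifted in $\theta$ by $\theta_j$, subconverge smoothly to a rescaled flow of closed convex hypersurfaces. Such a limit has $V>0$ by the strong maximum principle. Since $F\leq C_0$ and $y\geq c$, it is strictly convex, exactly as in the proof of Proposition \ref{point}. Hence the support functions $\tilde\sigma=\sigma/\sqrt{2\tau}$ also subconverge smoothly.

We have $\tilde\sigma_\theta=\tilde\sigma-\tilde V$, where $\tilde V$ is the speed of the rescaled hypersurface. So $W=\tilde\sigma_\theta$ solves $W_\theta=\mathcal LW+W$. If $W(\cdot,\theta)\equiv0$ for some $\theta$, the solution is a shrinker from then on. Otherwise, by Lemma \ref{sturm}, $W$ eventually has a fixed sign at the north pole $e$. Then $\tilde\sigma(e,\theta)$ converges to some number $\sigma_\infty$.

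Every limit flow therefore has $W(e,\theta)=0$ for all $\theta$. If it had $W(\cdot,\theta)\not\equiv0$ at some time, this would persist on an interval, contradicting Lemma \ref{sturm}. So every limit is a shrinker whose support function equals $\sigma_\infty$ at $e$. The difference of two such support functions is a time-independent solution of a linear parabolic equation as in Lemma \ref{sturm}, and it vanishes at $e$. It must then vanish identically, and so the limit is unique.
\end{proof}

\begin{theorem}\label{main}
Under AMCF, every closed, strictly convex hypersurface of revolution contracts to a point at a finite time $T$. Take this point as the origin, and let $\tau=T-t$.
\begin{enumerate}[label=(\roman*)]
\item If $\Lambda>0$, then $M_t/\sqrt{2\tau}$ converges smoothly to a shrinker.
\item If $\Lambda<0$, then for a $C^2$-open set of such hypersurfaces, containing all sufficiently elongated ellipsoids, the singularity is of type II. More precisely, let $\ell=\sqrt{|\Lambda|\tau|\log\tau|}$. Then, as $t\to T$,
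\begin{enumerate}[label=(\alph*)]
\item the image of $M_t$ under $(x,z)\mapsto(x/\sqrt{2F_0\tau},\,z/\ell)$ converges to the unit sphere in the Hausdorff distance;
\item $V=\frac{\ell}{2\tau}(|\nu_z|+o(1))$ uniformly on $M_t$;
\item the parabolic rescalings by $\ell/2\tau$ about the two poles subconverge smoothly to convex translators of unit speed, moving in opposite directions.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertion is Proposition \ref{point}, and (i) is Proposition \ref{conv}. Part (ii) follows from Propositions \ref{glue} and \ref{sharp}.
\end{proof}

\begin{corollary}\label{examples}
Let $\lambda>0$, and consider either of the flows
\begin{enumerate}
\item $V=H/(1+\lambda\nu_z^2)$, with $n\geq2$ and $\lambda_*=\frac1{n-1}$;
\item $V=H_\gamma$, where $\gamma=\sqrt{|x|^2+\lambda z^2}$, with $n\geq4$ and $\lambda_*=\frac{n-1}{n-3}$.
\end{enumerate}
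If $\lambda<\lambda_*$, every closed, strictly convex hypersurface of revolution converges to a shrinker after rescaling. If $\lambda\geq\lambda_*$, every such hypersurface develops a type II singularity with $L/R\to\infty$, and there is no shrinker of revolution. If $\lambda>\lambda_*$, the asymptotics (a)--(c) hold for all of them.
\end{corollary}

\begin{proof}
We check that $\Lambda$ has the sign of $\lambda_*-\lambda$, and that \eqref{G} holds for $\lambda\geq\lambda_*$. The claims then follow from Propositions \ref{conv}, \ref{all} and \ref{sharp}, since $L/R$ is constant on a self-similar solution.

In the first case $1/A=1+(1+\lambda)p^2$ and $B=(1+p^2)A$. So $\Lambda=2-2k\lambda$ and $y_*=k\lambda p^2$, and both assertions are immediate.

In the second case $m$ is the Euclidean norm, so $\Lambda=(n-1)-(n-3)\lambda$. Suppose that $\lambda\geq\lambda_*$, and set $\rho=\sqrt{(1+\lambda p^2)/(1+p^2)}$. This function increases with $|p|$ and takes values in $[1,\sqrt\lambda)$. We have
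\[B=\frac1\rho,\qquad\frac1A=\frac{(1+\lambda p^2)\rho}{\lambda},\qquad y_*=\frac k\lambda(1+\lambda p^2)(\rho-1).\]
Thus $p(1/A)'\geq2p^2$. Using $(1+\lambda p^2)\rho'=p\rho(\lambda-\rho^2)$, we find that
\[p\,y_*'=kp^2\Big(3\rho-2-\frac{\rho^3}{\lambda}\Big)\geq kp^2\Big(1-\frac1\lambda\Big)\geq2p^2,\]
because $3\rho-\rho^3/\lambda$ is increasing on $[1,\sqrt\lambda]$.
\end{proof}

\end{document}
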